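\documentclass[12pt]{amsart}
\usepackage{amsfonts,amssymb,amscd}

\def\ZZ{{\mathbb Z}}
\def\NN{{\mathbb N}}
\def\PP{{\mathbb P}}
\def\RR{{\mathbb R}}
\def\CC{{\mathbb C}}
\def\QQ{{\mathbb Q}}
\def\LL{{\mathbb L}}
\def\TT{{\mathbb S}}
\def\Aa{{\mathcal A}}
\def\Ba{{\mathcal B}}
\def\Ka{{\mathcal K}}
\def\Na{{\mathcal N}}
\def\Oa{{\mathcal O}}
\def\Ua{{\mathcal U}}
\def\Va{{\mathcal V}}
\def\Sol{{\rm Sol}}
\def\Sh{{\rm Sh}}
\def\Bx{{\rm Box}}
\def\Supp{{\rm Supp}}
\def\vol{{\rm vol}}
\def\lk{{\rm lk}}
\def\Db{{\rm D}^b}
\DeclareMathOperator*{\colim}{colim}
\DeclareMathOperator{\re}{Re}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{proposition}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{remark}[lemma]{Remark}

\title[Analytic continuation and Fourier--Mukai transforms]
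{Every analytic continuation of GKZ solutions is a Fourier--Mukai transform}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Borisov and Horja identified the Mellin--Barnes continuation of certain GKZ solutions across one wall with the $K$--theory action of a toric flop. We prove the corresponding statement for all paths, all solutions and all complex parameters, without the Calabi--Yau condition. The full solution space, rank jumps included, is dual to a $K$--group with supports of a toric Deligne--Mumford stack. Every path of nondegenerate coefficients between two large radius limits gives a derived equivalence, independent of the parameter, which induces the analytic continuation on these groups. An example shows that the solution space is in general not a complexified Grothendieck group, even for an integral parameter.
\end{abstract}

\maketitle

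\section{Introduction}

Fix a lattice $N\cong\ZZ^d$ with dual $M$, and vectors $\Aa=\{v_1,\dots,v_n\}$ which generate it. Put $A\lambda=\sum\lambda_jv_j$ and $\LL=\{l\in\ZZ^n: Al=0\}$, and let $K$ be the cone spanned by $\Aa$. For $\beta\in N_\CC$, the system of Gelfand, Kapranov and Zelevinsky \cite{GKZ} reads
\begin{equation}\label{eq:gkz}
(\partial^{l_+}-\partial^{l_-})\Phi=0\quad(l\in\LL),\qquad
\sum_{j=1}^n v_jz_j\partial_j\Phi=\beta\,\Phi .
\end{equation}
Its solutions continue along every path in the set $\Omega\subset(\CC^*)^n$ of those $z$ for which the Laurent polynomial $\sum z_jt^{v_j}$ is nondegenerate \cite{A}. A regular triangulation $\Sigma$ of $K$ defines a toric Deligne--Mumford stack $\PP_\Sigma$ \cite{BCS}. The triangulations whose Gamma series converge, on a domain $U_\Sigma$, are called convergent. They always exist. Under the Calabi--Yau condition, that $\Aa$ lies in an affine hyperplane missing the origin, every regular triangulation is convergent.

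Assuming this condition and $\beta\in N$, Borisov and Horja \cite{BH} defined a map $K_0(\PP_\Sigma,\CC)^\vee\to\Sol(U_\Sigma)$. Their main result \cite[Theorem 5.4]{BH} says that, for two adjacent triangulations, this map intertwines the pull--push functor of the flop with analytic continuation along one particular path. The map is in general neither injective nor surjective. It cannot be surjective at parameters where the rank of \eqref{eq:gkz} jumps \cite{SST,MMW,Be}. Borisov and Horja asked for a $K$--theoretic framework valid for general $\beta$, and for the $K$--theoretic meaning of their leading term module \cite[Section 1 and Remark 3.9]{BH}.

For a single wall, Coates, Iritani and Jiang \cite{CIJ} proved an equivariant version, and Matsubara-Heo \cite{MH} gave connection formulas for generic $\beta$. Han \cite{Han} obtained isomorphisms by replacing \eqref{eq:gkz} with the better behaved systems of \cite{BH2}, which have no rank jumps, at parameter zero. For arbitrary paths, \v Spenko and Van den Bergh \cite{SV1} matched the equivalences of \cite{HS} with the monodromy when $\Aa$ is quasi-symmetric and $\beta$ is nonresonant. In \cite{SV2} they constructed an action on the derived category of the toric boundary. Barbieri, Hanlon and Hicks \cite{BHH} treated the $A_{n-1}$ surface singularities by moving a mirror Legendrian.

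We remove the restrictions on the path, the solution, the parameter and $\Aa$ together. In section \ref{sec:sol} we define a finite dimensional space $\Ka_\Sigma(\beta)$ from the equivariant $K$--theory of $\PP_\Sigma$ by imposing, in each twisted sector, a support condition which records the holes of the semigroup $\NN\Aa$. Our main result is theorem \ref{thm:main}. \emph{For any $\Aa$, any convergent $\Sigma,\Sigma'$ and any path $p$ in $\Omega$ from $U_\Sigma$ to $U_{\Sigma'}$, there is a Fourier--Mukai equivalence $FM_p:\Db(\PP_{\Sigma'})\to\Db(\PP_\Sigma)$, with a torus equivariant lift, such that for every $\beta\in N_\CC$}
\begin{equation}\label{eq:main}
\begin{CD}
\Ka_\Sigma(\beta)^\vee @>{MS_\Sigma}>> \Sol(U_\Sigma)\\
@V{FM_p^\vee}VV @VV{AC_p}V\\
\Ka_{\Sigma'}(\beta)^\vee @>{MS_{\Sigma'}}>> \Sol(U_{\Sigma'})
\end{CD}
\end{equation}
\emph{is a commutative diagram of isomorphisms.} Here $\Sol$ is the space of all holomorphic solutions and $AC_p$ is analytic continuation. The theorem covers the better behaved systems as well. For the path of \cite{BH}, the functor $FM_p$ acts on $K$--theory as the pull--push functor does (proposition \ref{prop:wall}); we do not compare the two functors themselves.

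If $\beta\in N$ and every face of $\Aa$ generates a saturated sublattice, then $\Ka_\Sigma(\beta)$ is the complexified Grothendieck group of the sheaves supported on an explicit closed substack (corollary \ref{cor:sat}). One would like such a description for every $\Aa$. Proposition \ref{prop:no} shows that none exists, since the monodromy can have a nonreal trace.

The proof draws on several earlier ideas. Our support conditions are a geometric form of Saito's invariants \cite{Sa}. In the Calabi--Yau case, Okuyama and Saito \cite{OS} showed that perturbing exponents in all of $\CC^n$ yields all series solutions, and theorem \ref{thm:sol} is a $K$--theoretic counterpart of that result. In section \ref{sec:fun} we construct $FM_p$ by moving the Legendrian of the coherent--constructible correspondence, a strategy found in \cite{Hl,Zh,BHH}. The argument is modelled on the invariance of wrapped categories under deformation of the stop \cite{GPS}, in the sheaf language of Kuo \cite{Kuo}. It works for every path because inverse moment maps give a pair of Hamiltonians whose Poisson bracket stays positive up to the large radius limits. In section \ref{sec:per} we integrate over characteristic cycles, following \cite{Ir,Fa,AFW}. Section \ref{sec:vs} combines the three parts.

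{\it Notation.} We write $|l|=\sum l_j$, $\Vert l\Vert=\sum|l_j|$ and $\Gamma(1+\lambda)=\prod\Gamma(1+\lambda_j)$, and $l=l_+-l_-$ is the splitting into positive and negative parts. For a set of indices $J$ we put $\ZZ J=\sum_{j\in J}\ZZ v_j$. Simplicial cones are identified with their index sets, $\Sigma(d)$ is the set of maximal cones, and $\vol(\sigma)=[N:\ZZ\sigma]$. All $K$--groups have complex coefficients.

\section{GKZ solutions with values in $K$--theory with supports}\label{sec:sol}

Let $Q\subset N$ be a nonempty finite union of translates of $\NN\Aa$. We consider families of functions $(\Phi_c)_{c\in Q}$ with
\begin{equation}\label{eq:Q}
\partial_j\Phi_c=\Phi_{c+v_j},\qquad \sum_j v_jz_j\partial_j\Phi_c=(\beta-c)\Phi_c .
\end{equation}
For $Q=\NN\Aa$ this is \eqref{eq:gkz}. The lattice points of $K$ and of its interior $K^\circ$ give the better behaved systems. We omit $Q$ from the notation.

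\subsection{Fans and limit points}

The \emph{cells} of $\omega\in\RR^n_{>0}$ are the sets $\{j:\langle m,v_j\rangle=\omega_j\}$, where $m\in M_\RR$ satisfies $\langle m,v_j\rangle\le\omega_j$ for all $j$. They span a fan supported on $K$. Let $\Pi$ be the fan of $(1,\dots,1)$. A generic $\omega$ gives a simplicial fan $\Sigma$, a regular triangulation.

For $\sigma\in\Sigma(d)$ and $j\notin\sigma$, let $l^{\sigma,j}\in\LL_\QQ$ be the relation supported on $\sigma\cup\{j\}$ with $j$-th entry $1$. The chamber of $\Sigma$ is the open cone $C_\Sigma\subset\RR^n$ on which all $\omega\cdot l^{\sigma,j}$ are positive. We call $\Sigma$ \emph{convergent} if all $|l^{\sigma,j}|\ge0$. Each cone of $\Sigma$ is then a subset of a cell of $\Pi$. Perturbing $(1,\dots,1)$ produces such fans, and from now on all triangulations are convergent.

\begin{lemma}\label{lem:rel}
If $J\notin\Sigma$, there is $l\in\LL$ which is positive on $C_\Sigma$, with $|l|\ge0$ and $l_j\le0$ for $j\notin J$.
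\end{lemma}

\begin{proof}
Choose $\sigma\in\Sigma(d)$ containing $\sum_{j\in J}v_j$, and take a positive multiple of $\sum_{j\in J\setminus\sigma}l^{\sigma,j}$.
\end{proof}

For $z\in(\CC^*)^n$, define $\Va_z\subset\CC^n$ by the equations
$$u^{l_+}=z^lu^{l_-}\quad(l\in\LL,\ |l|=0),\qquad u^{l_+}=0\quad(l\in\LL,\ |l|>0).$$
Its points are the vectors with $u_j=z_jt^{v_j}$ on a cell of $\Pi$ and $u_j=0$ elsewhere, for $t\in{\rm Hom}(N,\CC^*)$ \cite[Section 3]{A}. The nondegenerate locus is
$$\Omega=\{z: Au\ne0\ \text{for all nonzero}\ u\in\Va_z\}.$$
It is invariant under $z\mapsto e^{i\phi}z$.

Over $\Omega$ the principal symbols of \eqref{eq:gkz} have no common nonzero root. So, locally, all derivatives of some order $k$ of a solution are combinations of lower ones, with coefficients holomorphic in $z$ and polynomial in $\beta$. Hence the solution spaces of \eqref{eq:gkz} and \eqref{eq:Q} are finite dimensional. Moreover, solutions continue along paths in $\Omega$, and holomorphic dependence on parameters is preserved.

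We say that $z$ \emph{tends to the limit point of} $\Sigma$ if $z^l\to0$ for every $l\in\LL$ positive on $C_\Sigma$. Lemma \ref{lem:rel} gives the following at once.

\begin{lemma}\label{lem:lim}
Let $z$ tend to the limit point of $\Sigma$, and let $u=u(z)$ be unit vectors with $|u^{l_+}|\le|z^l|$ for all $l\in\LL$ with $|l|\ge0$. Then the nonzero coordinates of any limit of the $u$ form a cone of $\Sigma$.
\end{lemma}

Such a limit is not killed by $A$. Hence, for $\omega_0$ deep in $C_\Sigma$, the convex domain
$$U_\Sigma=\{\log z\in\CC^n:-\log|z|\in\omega_0+C_\Sigma\}$$
lies over $\Omega$. We also require $\omega_0\cdot l^{\sigma,j}\ge\Vert l^{\sigma,j}\Vert\log(8n)$. A \emph{base point} of $\Sigma$ is a point of $U_\Sigma$ with all $\arg z_j=-\pi$. Base points form a convex set, and all our paths run between base points.

\subsection{$K$--theory with supports}

The torus $T=N\otimes\CC^*$ acts on $\PP_\Sigma$. Let $R_j$ be the class of the equivariant line bundle attached to $v_j$, and put
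$$V_\Sigma=\bigcup_{\tau\in\Sigma}(\CC^*)^\tau\subset(\CC^*)^n,\qquad (\CC^*)^\tau=\{r:r_j=1\text{ for }j\notin\tau\}.$$
The map $V_\Sigma\to T$ induced by $A$ is finite. The orbit $O_\tau$ has $K^T(O_\tau)=\CC[(\CC^*)^\tau]$. So restriction to orbits turns an equivariant class into a function on $V_\Sigma$, and $R_j$ into $r_j$.

\begin{lemma}\label{lem:k}
We have $K^T(\PP_\Sigma)=\CC[V_\Sigma]$. If $Z=\bigcup_{\tau\in\Ua}O_\tau$ is closed, the Grothendieck group $K^T(Z)$ of equivariant coherent sheaves on $Z$ embeds as the ideal generated by the products $\prod_{j\in\tau}(1-R_j^{-1})$, $\tau\in\Ua$.
\end{lemma}

\begin{proof}
By the localization sequence, $K^T(Z)$ is spanned by the classes $R^k[\Oa_{\overline O_\tau}]$ with $\tau\in\Ua$ and $k\in\ZZ^\tau$. They give the functions $r^k\prod_{j\in\tau}(1-r_j^{-1})$. As $\tau$ runs over all of $\Sigma$, these functions form a basis of $\CC[V_\Sigma]$.
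\end{proof}

Let $\Oa_\beta$ be the ring of holomorphic germs on $T$ at $e^{2\pi i\beta}$, with maximal ideal $\mathfrak m$. Let $\Bx(\Sigma,\beta)$ be the fiber of $V_\Sigma$ over this point. For $\beta\in N$ it is the set of twisted sectors. For $r\in(\CC^*)^n$ put $\tau(r)=\{j:r_j\ne1\}$, and choose $\gamma^r\in\CC^n$ supported on $\tau(r)$ with $e^{2\pi i\gamma^r}=r$. In the coordinates $R_j=r_je^{2\pi ix_j}$,
$$K^T(\PP_\Sigma)\otimes_{\CC[T]}\Oa_\beta=\bigoplus_{r\in\Bx(\Sigma,\beta)}K_r .$$
Here $K_r$ is the quotient of $\CC\{x_1,\dots,x_n\}$ by the monomials $x^a$ for which $\tau(r)\cup\{j:a_j>0\}\notin\Sigma$. The ideal $\mathfrak mK_r$ is generated by the components of $Ax$.

\begin{definition}
Put
$$\Ua_r=\{\tau\in\Sigma:\ \tau\supset\tau(r),\ \beta-A\gamma^r\in Q+\ZZ\tau\},\qquad Z_r=\bigcup_{\tau\in\Ua_r}O_\tau .$$
The substack $Z_r$ is closed. Let $I_r\subset K_r$ be the ideal generated by $K^T(Z_r)$, and set
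$$I_\Sigma(\beta)=\bigoplus_r I_r,\qquad \Ka_\Sigma(\beta)=I_\Sigma(\beta)/\mathfrak mI_\Sigma(\beta).$$
\end{definition}

The ideal $I_r$ is generated by the monomials $\prod_{j\in\tau\setminus\tau(r)}x_j$, $\tau\in\Ua_r$. Equivalently, it consists of the germs at $r$ which vanish on $(\CC^*)^\tau$ for all $\tau\in\Sigma\setminus\Ua_r$ containing $\tau(r)$.

If $F$ is the smallest face of $K$ containing $\tau$, then
\begin{equation}\label{eq:face}
Q+\ZZ\tau=Q+\ZZ(\Aa\cap F).
\end{equation}
Indeed, a multiple of $\sum_{j\in\tau}v_j$ is a combination of all the vectors of $\Aa\cap F$ with positive integer coefficients.

\subsection{The mirror isomorphism}

For $\lambda\in\CC^n$ let $\Supp(\lambda)=\{j:\lambda_j\notin\ZZ_{\ge0}\}$ and $h_\lambda(x)=1/\Gamma(1+\lambda+x)$. If $e^{2\pi i\lambda}=r$, then $h_\lambda$ is a unit times the product of the $x_j$ with $j\in\Supp(\lambda)\setminus\tau(r)$. For $r\in(\CC^*)^n$ over $e^{2\pi i\beta}$, let
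$$E_r=\{\lambda\in\gamma^r+\ZZ^n:\beta-A\lambda\in Q\}.$$
This set is stable under lowering any coordinate by one.

\begin{lemma}\label{lem:supp}
A set $J\supset\tau(r)$ is the support of an element of $E_r$ if and only if $\beta-A\gamma^r\in Q+\ZZ J$. In particular, for $r\in\Bx(\Sigma,\beta)$ the $h_\lambda$ with $\lambda\in E_r$ generate $I_r$.
\end{lemma}

\begin{proof}
If $\lambda\in E_r$ has support $J$, write $\beta-A\gamma^r=(\beta-A\lambda)+A(\lambda-\gamma^r)$. The entries of $\lambda-\gamma^r$ outside $J$ are nonnegative, so this lies in $Q+\ZZ J$. Conversely, let $\beta-A\gamma^r=c+Ak$ with $c\in Q$ and $k\in\ZZ^J$. Changing $c$, we can make $k_j<0$ for all $j\in J$. Then take $\lambda=\gamma^r+k$.
\end{proof}

For $b\in N_\CC$ define the Gamma series
$$\Xi_\Sigma(z,b)=\bigoplus_{r\in\Bx(\Sigma,b)}\ \sum_{\lambda\in\gamma^r+\ZZ^n,\ A\lambda=b}z^{\lambda+x}h_\lambda(x)\ \in\ K^T(\PP_\Sigma)\otimes\Oa_b .$$
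A nonzero term has $\Supp(\lambda)\subset\sigma$ for some $\sigma\in\Sigma(d)$. Then $\lambda$ differs from $\sum_{j\notin\sigma}\lambda_jl^{\sigma,j}$ by a vector depending only on $\sigma$ and $b$. So $|k|$ is bounded below, where $k=\lambda-\gamma^r$. For bounded $x$, Stirling's formula and the multinomial theorem give
$$|h_\lambda(x)|\le C\,2^{\Vert k\Vert}\frac{\prod_{k_j<0}|k_j|!}{\prod_{k_j>0}k_j!}\le C'(4n)^{\Vert k\Vert}.$$
By the choice of $\omega_0$, the series converges normally on $U_\Sigma$.

As $b$ varies, these germs form a global section of $K^T(\PP_\Sigma)\otimes\Oa_{N_\CC}$. We have $\partial_j\Xi_\Sigma(z,b)=\Xi_\Sigma(z,b-v_j)$, and the value $\Xi_\Sigma(z,b)(r)$ at $x=0$ solves \eqref{eq:gkz} with parameter $b$. By lemma \ref{lem:supp}, $\Xi_\Sigma(z,\beta-c)\in I_\Sigma(\beta)$ for $c\in Q$.

\begin{theorem}\label{thm:sol}
The formula $MS_\Sigma(u)=\big(u(\Xi_\Sigma(z,\beta-c))\big)_{c\in Q}$ defines an isomorphism from $\Ka_\Sigma(\beta)^\vee$ onto the space $\Sol(U_\Sigma)$ of holomorphic solutions of \eqref{eq:Q}.
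\end{theorem}

\begin{proof}
The operator $\sum v_jz_j\partial_j-\beta+c$ multiplies $\Xi_\Sigma(z,\beta-c)$ by $Ax$, so $MS_\Sigma(u)$ is a solution. The coefficient of $z^\lambda(\log z)^a/a!$ in it is $u(x^ah_\lambda)$. Injectivity follows from lemma \ref{lem:supp}.

Let $(\Phi_c)$ be a solution. The translations of $\log z$ by $2\pi i\ZZ^n$ act on the finite dimensional space $\Sol(U_\Sigma)$. So each $\Phi_c$ is a finite sum of expressions $z^\gamma(\log z)^a$ times a Laurent series convergent on $U_\Sigma$. The equations do not mix different cosets of $\ZZ^n$. We may therefore assume that all exponents lie in $\gamma^r+\ZZ^n$ for one $r\in(\CC^*)^n$.

Write $\Phi_c=\sum z^\lambda p_\lambda(\log z)$. The Euler equations force $A\lambda=\beta-c$, so the terms of all the $\Phi_c$ together are indexed by $E_r$. There is a unique functional $u_\lambda$ on the ideal $(h_\lambda)\subset\CC\{x\}$, vanishing on series of high order, with $p_\lambda(\log z)=u_\lambda(z^xh_\lambda)$. The Euler equations say that $u_\lambda$ kills $(Ax)(h_\lambda)$. Since
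$$\partial_j(z^{\lambda+x}h_\lambda)=z^{\lambda-e_j+x}h_{\lambda-e_j},$$
the remaining equations say that $u_{\lambda-e_j}$ is the restriction of $u_\lambda$.

A monomial lying in both $(h_\lambda)$ and $(h_\mu)$ lies in $(h_{\min(\lambda,\mu)})$, with the minimum taken coordinatewise. Hence the $u_\lambda$ agree on monomials. They define a functional $u$ on the monomial ideal $\tilde I=\sum_{\lambda\in E_r}(h_\lambda)$. It vanishes in high degree, because finitely many $h_\lambda$ generate $\tilde I$, and it kills $(Ax)\tilde I$.

It remains to show that $u$ factors through $I_r$, and that $u=0$ if $r\notin V_\Sigma$. By lemma \ref{lem:supp}, it is enough to prove that $u_\lambda=0$ whenever $J=\Supp(\lambda)\notin\Sigma$. Suppose not, and let $x^a\in(h_\lambda)$ have maximal degree subject to $u(x^a)\ne0$. Take $l$ as in lemma \ref{lem:rel} and put $\mu=\lambda-kl$. For large $k$, $\Supp(\mu)$ is a fixed subset of $J$. So $h_\mu=x^{a'}(\kappa_k+O(x))$ with a fixed $a'\le a$, and Stirling's formula gives
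$$|\kappa_k|\ge C^{-k}(k!)^{|l|}\ge C^{-k}.$$
By maximality of $a$, the coefficient of $z^\mu(\log z)^{a-a'}/(a-a')!$ in $\Phi_{\beta-A\lambda}$ is $\kappa_ku(x^a)$. This contradicts convergence at the points of $U_\Sigma$ with $|z^l|<1/C$.
\end{proof}

\begin{remark}\label{rem:bh}
In the setting of \cite{BH}, the monomial factors of the $h_\lambda$ are the generators of the leading term module $M(\beta)$ of \cite[Definition 2.13]{BH}. Thus the space $M(\beta)/ZM(\beta)$ of that paper is $\Ka_\Sigma(\beta)$. The mirror map of \cite{BH} is $MS_\Sigma$ composed with the transpose of the map $\Ka_\Sigma(\beta)\to K_0(\PP_\Sigma,\CC)$ which forgets supports.
\end{remark}

\section{Derived equivalences along paths}\label{sec:fun}

We first complete the fans. If $K\ne N_\RR$, fix $v_0\in N$ with $-v_0\in K^\circ$. For each cell $S$ of $\Pi$ or of $\Sigma$ lying in $\partial K$, add the cell $S\cup\{0\}$. This gives complete fans $\bar\Pi$ and $\bar\Sigma$, and $\PP_\Sigma$ is open in $\PP_{\bar\Sigma}$. If $K=N_\RR$, nothing is added. Let $\nu$ be the function on $N_\RR$ which is linear on the cones of $\bar\Pi$ and equals $1$ at the vectors of each cell.

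\subsection{Constructible sheaves}

Let $\pi:M_\RR\to\TT=M_\RR/M$ be the projection. We write points of the cotangent bundles as $(m,\xi)$ with $\xi\in N_\RR$. Our conventions on sheaves and isotopies, and the facts (S1)--(S4), are in appendix \ref{app:sh}. Put
$$\Lambda_\Sigma=\bigcup_{\tau\in\bar\Sigma}\{m:\langle m,v_j\rangle\in\ZZ\text{ for }j\in\tau\}\times\tau .$$

We use the coherent--constructible correspondence of Fang, Liu, Treumann and Zaslow \cite{FLTZ} and Kuwagaki \cite{Kuw}, composed with $m\mapsto-m$. It sends the direct image of the line bundle $R^k$ from the chart of $\tau$ to the constant sheaf on $\{m:\langle m,v_j\rangle<k_j,\ j\in\tau\}$, extended by zero and shifted by $d$. The results are as follows.

\begin{itemize}
\item[(C1)] $\Db_T(\PP_{\bar\Sigma})$ is equivalent to the category of compactly supported constructible objects of $\Sh_{\Lambda_\Sigma}(M_\RR)$. Twists by characters correspond to translations.
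\item[(C2)] ${\rm QCoh}(\PP_{\bar\Sigma})\cong\Sh_{\Lambda_\Sigma}(\TT)$. Here $\Db(\PP_{\bar\Sigma})$ corresponds to the constructible objects, and forgetting equivariance corresponds to $\pi_!$. Direct images from the open substack of a subfan with support $E$ correspond to sheaves with microsupport in $\TT\times E$.
\end{itemize}

The last statement is Kuwagaki's theorem for the subfan. For $\sigma\in\bar\Sigma(d)$ and $k\in\ZZ^\sigma$, let $m_{\sigma,k}$ be the point with $\langle m,v_j\rangle=k_j$ for $j\in\sigma$. The \v Cech resolution of a line bundle gives one more property.

\begin{itemize}
\item[(C3)] The multiplicity of $\{m_{\sigma,k}\}\times\sigma$ in the characteristic cycle of $G\in\Db_T(\PP_{\bar\Sigma})$ is the coefficient of $r^k$ in the restriction of $[G]$ to $(\CC^*)^\sigma$.
\end{itemize}

\subsection{Two Hamiltonians}

For $z\in\Omega$, the map $A:\Va_{|z|}\cap\RR^n_{\ge0}\to K$ is a homeomorphism. This is the moment map theorem \cite[Section 4.2]{Fu}, applied to each cell. Call its inverse $a^z$. For the limit point of $\Sigma$, let $a^\Sigma(\xi)$ be the coordinates of $\xi$ in the cone of $\Sigma$ containing it.

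We extend both maps to $N_\RR$ by
$$a_0(\xi)=\min\{s\ge0:\xi-sv_0\in K\},\qquad a_j(\xi)=a_j(\xi-a_0(\xi)v_0).$$
They are homogeneous of degree one, and $\sum a_j=\nu$. The map $a^z(\xi)$ is locally bounded and has closed graph, so it is continuous in $(z,\xi)$. By lemma \ref{lem:lim}, $a^z/\nu\to a^\Sigma/\nu$ uniformly as $z$ tends to the limit point of $\Sigma$.

Put $\theta_j=\alpha_j+2\pi\langle m,v_j\rangle$. Here $\alpha_j=\arg(-z_j)$ and $\alpha_0=0$; at a limit point all $\alpha_j$ are $0$. Define functions on $T^*\TT$ by
$$f=\sum_j a_j(\xi)\cos\theta_j,\qquad g=-\sum_j a_j(\xi)\sin\theta_j .$$
At the limit point of $\Sigma$ we have $\Lambda_\Sigma=\{f=\nu\}\subset\{g=0\}$. Where $a$ is differentiable,
\begin{equation}\label{eq:br}
\{f,g\}=2\pi\sum_{i,j}B_{ij}\cos(\theta_i-\theta_j),\qquad B_{ij}=a_i\,\partial_{v_i}a_j .
\end{equation}

Prolong a path $p$ at both ends by rays of base points which tend to the limit points. This gives a continuous family $(a_s,f_s,g_s)$, $0\le s\le1$, with the limit points at $s=0,1$. A homotopy of paths gives a compact family in the same way.

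\begin{lemma}\label{lem:br}
The maps $a$ are Lipschitz, with a constant independent of $z$, and $B$ is symmetric. On each of these compact families there is $c\in(0,1]$ with $\{f,g\}\ge c\nu$ almost everywhere. At a limit point $\{f,g\}=2\pi\nu$.
\end{lemma}

\begin{proof}
Inside a maximal cone of $\bar\Pi$ (of $\bar\Sigma$, at a limit point) with cell $S$, each $a_j$, $j\in S$, is a constant times $e^{\langle\rho,v_j\rangle}$ for some $\rho=\rho(\xi)\in M_\RR$. Hence
$$\partial_va_j=a_jH^{-1}(v_j,v),\qquad H=\sum_{j\in S}a_j\,v_j\otimes v_j ,$$
and $B$ is symmetric. By the Cauchy--Binet formula, this derivative is a convex combination of the inverses of $A|_{\RR^\sigma}$ over the bases $\sigma\subset S$. The weights are proportional to $\vol(\sigma)^2\prod_{j\in\sigma}a_j$. This gives the Lipschitz bound.

By \eqref{eq:br}, $\{f,g\}=2\pi H^{-1}(w,\bar w)$ with $w=\sum a_je^{i\theta_j}v_j$. We claim that $w\neq0$ for all $\xi\ne0$. For $z\in\Omega$, this holds because $(-a_je^{i\theta_j})_{j\ge1}\in\Va_z$ and $v_0$ is not in the span of a proper face of $K$. At a limit point it holds by linear independence. By compactness, $|w|/\nu$ has a positive lower bound. Since $H=O(\nu)$, the inequality follows. At a limit point $B$ is diagonal, with entries $a_j$.
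\end{proof}

An \emph{$\epsilon$-smoothing} is a map $\tilde a$ with nonnegative components, homogeneous of degree one and smooth for $\xi\neq0$, such that:
\begin{itemize}
\item[(a)] $\tilde a_j$ vanishes near every cone of $\bar\Pi$ whose cell omits $j$;
\item[(b)] $\Vert\tilde a-a\Vert<\epsilon\nu$, and the derivative of $\tilde a$ is bounded by $C_0$;
\item[(c)] $2\pi\sum_{i,j}a_i\,\partial_{v_i}\tilde a_j\cos(\theta_i-\theta_j)>(c-\epsilon)\nu$.
\end{itemize}
By lemma \ref{lem:sm}, these exist for a fixed $C_0$ and all $\epsilon>0$. At a limit point we can even have (a) for $\bar\Sigma$ and (c) with $c=2\pi$. We call such a smoothing \emph{adapted}. The conditions are convex in $\tilde a$ and open in the parameter of the family. So partitions of unity give smooth families of smoothings, and any two such families can be joined by a segment.

Let $\tilde f,\tilde g$ be formed from $\tilde a$. Then $\{\tilde f,\tilde g\}\ge(c-O(\epsilon))\nu$. By (a), their Hamiltonian vector fields are tangent to $\TT\times\tau^\circ$ for every cone $\tau$ of $\bar\Pi$, so their flows preserve these sets. Along the flow of $-\tilde f$ we have $\dot\nu=2\pi\tilde g$, and along that of $\tilde g$ we have $\dot\nu=2\pi\tilde f$. Thus $|\dot\nu|\le4\pi\nu$ in both cases. Also
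\begin{equation}\label{eq:ric}
\dot q=\{\tilde f,\tilde g\}/\nu-2\pi q^2,
\end{equation}
where $q=\tilde g/\nu$ for the first flow and $q=\tilde f/\nu$ for the second.

\begin{lemma}\label{lem:wrap}
Let $f,g$ belong to the limit point of $\Sigma$, and put $\Na_\kappa=\{f>(1-\kappa)\nu\}$ for $0<\kappa<1$. A compact set $S\subset\{g>0\}$ can be moved into any $\Na_\kappa$ by an isotopy which is positive along $S$, keeps $S$ in $\{g>0\}$, and preserves the cones of $\bar\Pi$. If $S\subset\Na_{\kappa'}$, the isotopy can be chosen to keep $S$ in $\Na_{\kappa'}$.
\end{lemma}

\begin{proof}
Use the flow of $\tilde g$ for an adapted smoothing. As $f^2+g^2\le\nu^2$, the ratio $f/\nu$ is bounded away from $-1$ on $S$. By \eqref{eq:ric}, $\dot q\ge2\pi(1-q^2)-O(\epsilon)$. So for small $\epsilon$ the set $S$ reaches $\Na_\kappa$ in a time $t_1$ independent of $\epsilon$, without leaving $\Na_{\kappa'}$. Meanwhile $\tilde g$ is conserved, and $\nu$ grows at most by the factor $e^{4\pi t_1}$. For small $\epsilon$, both $\tilde g$ and $g$ therefore stay positive.
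\end{proof}

Apply the lemma repeatedly with $\kappa\to0$. For a sheaf $F$ with microsupport in $S$, we get continuation maps $F\to F_1\to F_2\to\cdots$, natural in $F$. By (S3), the projection $L_{\Lambda_\Sigma}$ inverts them. Their colimit has microsupport in $\bigcap_\kappa\overline{\Na}_\kappa=\Lambda_\Sigma$. Hence
\begin{equation}\label{eq:col}
L_{\Lambda_\Sigma}F=\colim_k F_k .
\end{equation}

\subsection{The functors}

Let $p$ run from $\Sigma$ to $\Sigma'$, and put $\delta=c/10$. Choose a smooth family of smoothings with $\{\tilde f_s,\tilde g_s\}\ge c\nu/2$ and $\epsilon<\delta$. Let $\psi_s$ be the isotopy with Hamiltonian $-C\tilde f_s$. Along it, as long as $q=\tilde g_s/\nu$ lies in $[-\delta,\delta]$, equation \eqref{eq:ric} gives
$$\dot q\ge Cc/4-\max|\partial_s\tilde g_s|/\nu .$$
Take $C$ so large that the right side exceeds $2\delta$. Then the condition $q\ge\delta$ persists, and $q\ge-\delta$ at $s=0$ implies $q\ge\delta$ at $s=1$. In particular, $\psi=\psi_1$ satisfies
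\begin{equation}\label{eq:psi}
\psi(\{g_0\ge0\})\subset\{g_1>0\}.
\end{equation}
On both $\TT$ and $M_\RR$ we define
$$\Psi_p=L_{\Lambda_{\Sigma'}}\circ\psi:\ \Sh_{\Lambda_\Sigma}\to\Sh_{\Lambda_{\Sigma'}}.$$

\begin{proposition}\label{prop:fun}
Up to isomorphism, $\Psi_p$ depends only on the homotopy class of $p$. It is the identity for a constant path, and $\Psi_{p'}\Psi_p\cong\Psi_{pp'}$, where $pp'$ is $p$ followed by $p'$. In particular, $\Psi_p$ is an equivalence. For every union $E$ of cones of $\bar\Pi$, it preserves the property of having microsupport in $\TT\times E$.
\end{proposition}

\begin{proof}
Take two choices of $\psi$ for homotopic paths. By convexity of the smoothing conditions, and by increasing $C$, we can join them by a family of maps which all satisfy \eqref{eq:psi}. The image of $\Lambda_\Sigma$ then never meets $\Lambda_{\Sigma'}\subset\{g_1=0\}$. By (S1) and (S2), the two functors are isomorphic.

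For a constant path, use one adapted smoothing. Then $\tilde g=0$ and $\tilde f>0$ on $\Lambda_\Sigma$. For $s>0$ we have $\tilde g>0$ on $\psi_s(\Lambda_\Sigma)$, so this set is disjoint from $\Lambda_\Sigma$. The reversed isotopy is positive along it, since $\tilde f$ is conserved. By (S3), $G=\colim_{s\to0^+}\psi_sG$, and $L_{\Lambda_\Sigma}$ inverts the transition maps. Hence $\Psi_pG\cong G$.

Let $p'$ run from $\Sigma'$ to $\Sigma''$, with map $\psi'$. By \eqref{eq:psi}, the set $Z=\psi'^{-1}(\Lambda_{\Sigma''})$ is disjoint from $\{g_1\ge0\}$. So $L_{\Lambda_{\Sigma''}}\psi'=\psi'L_Z$ inverts the maps in \eqref{eq:col} for $F=\psi G$. Therefore
$$\Psi_{p'}\Psi_pG=\colim_k L_{\Lambda_{\Sigma''}}\psi'F_k\cong L_{\Lambda_{\Sigma''}}\psi'\psi G=\Psi_{pp'}G.$$
The last assertion follows from \eqref{eq:col}, since all the isotopies preserve $\TT\times E$.
\end{proof}

By (C2), $\Psi_p$ is an equivalence ${\rm QCoh}(\PP_{\bar\Sigma})\to{\rm QCoh}(\PP_{\bar\Sigma'})$. It preserves compact objects, which are the constructible sheaves. A sheaf $G\in\Sh_{\Lambda_\Sigma}(M_\RR)$ is constant on the cells of a periodic hyperplane arrangement, and these cells are bounded. So $G$ is constructible with compact support exactly when $\pi_!G$ has finite dimensional stalks. Since $\Psi_p$ commutes with $\pi_!$ and with translations, (C1) gives a lift $\Db_T(\PP_{\bar\Sigma})\cong\Db_T(\PP_{\bar\Sigma'})$ commuting with twists by characters.

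By the last assertion of the proposition, $\Psi_p$ identifies the direct images from the open substacks defined by $E$. It therefore also identifies their left orthogonals, the complexes supported on the complements. For $E=K$ we obtain an equivalence ${\rm QCoh}(\PP_\Sigma)\to{\rm QCoh}(\PP_{\Sigma'})$, which has a Fourier--Mukai kernel by \cite{BFN}. We also obtain equivalences
$$\Psi_p:\Db(\PP_\Sigma)\to\Db(\PP_{\Sigma'}),\qquad \Psi_p:\Db_T(\PP_\Sigma)\to\Db_T(\PP_{\Sigma'}),$$
compatible with restriction from the completions.

\begin{definition}
We put $FM_p=\Psi_p^{-1}$.
\end{definition}

\section{Analytic continuation of period integrals}\label{sec:per}

Write $y=\rho+2\pi im\in M_\CC$ and $W_z=\sum_{j=1}^nz_je^{\langle y,v_j\rangle}$. The moment map
$$\mu_z(\rho)=\sum_{j=1}^n\hat a_jv_j,\qquad \hat a_j=|z_j|e^{\langle\rho,v_j\rangle},$$
is a diffeomorphism $M_\RR\to K^\circ$ \cite[Section 4.2]{Fu}. It identifies $M_\CC$ with $M_\RR\times K^\circ\subset T^*M_\RR$, and makes $\hat a$ a function of $\xi$.

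\begin{lemma}\label{lem:hat}
For $\epsilon>0$ there is $C$ such that $\Vert\hat a-a^z\Vert\le\epsilon\nu+C$ on $K^\circ$, uniformly for $z$ in a compact subset of $\Omega$ or on a prolonged path.
\end{lemma}

\begin{proof}
Since $\nu\le\Vert\hat a\Vert$, a sequence of counterexamples has $\Vert\hat a\Vert\to\infty$. Pass to a subsequence on which $\hat a/\Vert\hat a\Vert\to u$ and $z$ converges, possibly to a limit point. We have $\hat a^{l_+}=|z^l|\hat a^{l_-}$. So $u\in\Va_{|z|}$ for the limiting $z$; at a limit point, $u$ is supported on a cone by lemma \ref{lem:lim}. In both cases $u=a(Au)$ and $Au\ne0$. Hence $\Vert\hat a-a^z\Vert/\nu\to0$, a contradiction.
\end{proof}

It follows that
\begin{equation}\label{eq:dec}
\re W_{e^{i\phi}z}=-(f\cos\phi+g\sin\phi)+o(\nu)\qquad(\nu\to\infty).
\end{equation}
We call $\{f\cos\phi+g\sin\phi>0\}$ the \emph{decay region} at $e^{i\phi}z$.

Consider the closed form $\eta=e^{W_z-\langle y,b\rangle}dy$, with $dy$ normalized by $M$. Let $\Ba$ be the set of $b$ with $-\re b=\sum_{j=1}^n\kappa_jv_j$ and all $\kappa_j>\kappa_0$, for a large constant $\kappa_0$. For bounded $m$, the factor $|e^{-\langle y,b\rangle}|$ is comparable to $\prod\hat a_j^{\kappa_j}$. We have $\partial\rho/\partial\xi=(\sum\hat a_jv_j\otimes v_j)^{-1}$. So the derivatives of $\rho$ of a fixed order in $\xi$ and $z$ are bounded by fixed powers of $1+\nu$ and $1/\prod\hat a_j$.

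Now $\prod\hat a_j\to0$ at $\partial K$. Hence, for $b\in\Ba$, the extension of $\eta$ by zero is a closed $C^1$ form on $T^*M_\RR$. It decays exponentially, with its derivatives, in the decay region. Its contractions with constant vector fields on $M_\CC$ and with the $z$-derivatives of $\rho$ are also $C^1$ and decay in the same way.

Let $\zeta$ be a reduced $(d-1)$-cycle in the cosphere bundle of $M_\RR$ lying in the decay region. Close up the cone over $\zeta$ by a compact chain in the zero section, and let $P(\zeta;z,b)$ be the integral of $\eta$ over the result. Stokes' theorem has three consequences. First, $P$ depends only on the homology class of $\zeta$ in the decay region. Second, the variation of $\mu_z$ contributes nothing to the $z$-derivatives, so $P$ is holomorphic in $z$ and $\partial_jP(\zeta;z,b)=P(\zeta;z,b-v_j)$. Third, $P$ satisfies the Euler equations. Thus $P$ solves \eqref{eq:gkz} with parameter $b$.

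Call $b$ \emph{generic} if $\tau(r)\in\Sigma(d)$ for all $r\in\Bx(\Sigma,b)$. Suppose given Laurent polynomials $G=(G_\sigma)$ on the tori $(\CC^*)^\sigma$, and a function $\varphi$ on $\Bx(\Sigma,b)$. For generic $b$ put
$$\chi_\Sigma(G,\varphi)=\sum_{\sigma\in\Sigma(d)}\ \sum_{\substack{r\in\Bx(\Sigma,b)\\ \tau(r)=\sigma}}\frac{G_\sigma(r^{-1})\,\varphi(r)}{\vol(\sigma)\prod_{j\in\sigma}(1-r_j^{-1})}.$$

\begin{proposition}\label{prop:per}
Let $\zeta$ be a cycle on $\Lambda_\Sigma$ with multiplicity $n_{\sigma,k}$ along $\{m_{\sigma,k}\}\times\sigma$, and put $G_\sigma=\sum_kn_{\sigma,k}r^k$. For generic $b\in\Ba$, and $z$ near a sufficiently deep base point of $\Sigma$,
$$P(\zeta;z,b)=(-2\pi i)^d\,\chi_\Sigma(G,\Xi_\Sigma(z,b)).$$
\end{proposition}

\begin{proof}
By theorem \ref{thm:sol} and \eqref{eq:face}, the functions $\Xi_\Sigma(z,b)(r)$ form a basis of solutions. Write $P=\sum_rc_r\,\Xi_\Sigma(z,b)(r)$. Applying $\partial_j$ shows that $c_r$ is unchanged by $b\mapsto b-v_j$. So $c_r$ depends only on $r$. To compute it, put $\sigma=\tau(r)$ and take $b=A\lambda$, where $\lambda$ is supported on $\sigma$, $e^{2\pi i\lambda}=r$, and $\re\lambda_j\ll0$ for $j\in\sigma$.

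Choose $\omega\in C_\Sigma$ vanishing on $\sigma$, and let $z$ tend to the limit point along $ze^{-t\omega}$. For an exponent $\lambda'$ with $A\lambda'=b$ and support $\sigma'\in\Sigma(d)$,
$$\omega\cdot\lambda'=\omega\cdot(\lambda'-\lambda)=\sum_{j\notin\sigma'}(\lambda'_j-\lambda_j)\,\omega\cdot l^{\sigma',j}.$$
This has positive real part unless $\lambda'=\lambda$. So $P\to c_rz^\lambda/\Gamma(1+\lambda)$.

We now take the same limit in the integral. Any compact set of $\rho$ is eventually mapped by $\mu_z$ into the interior of $\sigma$. Over such a set the chain consists of the planes $m=m_{\sigma,k}$, with multiplicities $n_{\sigma,k}$. By lemma \ref{lem:hat}, on the whole chain $\re W_z\le C-\frac12\sum_{j\in\sigma}\hat a_j$. The integrand is therefore $O(e^{-c'|\rho|})$ for some $c'>0$, uniformly in $t$.

Over a cone $\tau$, the chain lies in the product of $\mu_z^{-1}(\tau^\circ)$ with a bounded part of a union of translates of $\tau^\perp$. As $\mu_z$ is the gradient of a strictly convex function, $\mu_z^{-1}(\tau^\circ)$ injects into $M_\RR/\tau^\perp$. On this product $|dy|$ is a constant times Lebesgue measure on $(M_\RR/\tau^\perp)\times\tau^\perp$. So the contribution of large $|\rho|$ is uniformly small, and
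$$P\ \longrightarrow\ \frac{G_\sigma(r^{-1})}{\vol(\sigma)}\prod_{j\in\sigma}\Gamma(-\lambda_j)|z_j|^{\lambda_j}.$$
Since $\arg z_j=-\pi$, the reflection formula gives
$$\Gamma(-\lambda_j)|z_j|^{\lambda_j}=\frac{-2\pi i}{1-r_j^{-1}}\cdot\frac{z_j^{\lambda_j}}{\Gamma(1+\lambda_j)}.$$
Comparing the two limits gives the stated value of $c_r$.
\end{proof}

Let $\zeta(G)$ be the boundary at infinity of the characteristic cycle of $G$.

\begin{proposition}\label{prop:ac}
For $G\in\Db_T(\PP_{\bar\Sigma})$ and $b\in\Ba$ generic for $\Sigma$ and $\Sigma'$, the continuation of $P(\zeta(G);z,b)$ along $p$ is $P(\zeta(\Psi_pG);z,b)$.
\end{proposition}

\begin{proof}
We first choose balls which detect multiplicities on $\Lambda_{\Sigma'}$. For a point $m=m_{\sigma,k}$ of this Lagrangian, take a generic center $m'$ such that the differential of $|\cdot-m'|^2$ at $m$ lies in the interior of $\sigma$. Let $B_\pm$ be the closed balls about $m'$ with radii slightly above and below $|m-m'|$. Their conormals miss $\Lambda_{\Sigma'}$. Between the two radii, the outward conormal sphere crosses $\Lambda_{\Sigma'}$ once, transversally, at $\{m\}\times\sigma$. So the multiplicity there of any cycle on $\Lambda_{\Sigma'}$ is the difference of its linking numbers with $B_+$ and $B_-$.

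Make these choices $M$-periodically. Take $\kappa'$ so small that $\Na_{\kappa'}$ misses the conormals of all these balls. Then take $\kappa$ so small that $\Na_\kappa$ deforms into $\Lambda_{\Sigma'}$ inside $\Na_{\kappa'}$. This is possible because $\Lambda_{\Sigma'}$ is a compact polyhedron at infinity.

Now move $\Lambda_\Sigma$ in three steps.
\begin{itemize}
\item[1.] Apply the flow of $-\tilde f_0$ for unit time. Since $\tilde f_0$ is conserved and $\nu$ grows at most by $e^{4\pi}$, for small $\epsilon$ the set stays in $\{f_0>0\}$. By \eqref{eq:ric} it stays in $\{q\ge-\delta\}$ and ends in $\{q\ge\delta\}\subset\{g_0>0\}$.
\item[2.] Apply $\psi_s$. The set stays in $\{q\ge\delta\}\subset\{g_s>0\}$.
\item[3.] Move it inside $\{g_1>0\}$ into $\Na_\kappa\subset\{f_1>0\}$, by lemma \ref{lem:wrap}.
\end{itemize}
Let $\varphi$ be the composite isotopy.

The path $p$ is homotopic to the path which turns $z$ into $iz$ through $e^{i\phi}z$, follows $i\cdot p$, and turns back. We make the turns close to the limit points, after steps 1 and 3. At those moments the cycle lies in $\{f>0,\ g>0\}$. By \eqref{eq:dec}, the moving cycle is thus always in the decay region. So the continuation of $P(\zeta(G))$ is $P(\varphi\zeta(G))=P(\zeta')$, where $\zeta'$ is a cycle on $\Lambda_{\Sigma'}$ homologous to $\varphi\zeta(G)$ in $\Na_{\kappa'}$.

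By (S2), $\Psi_pG=L_{\Lambda_{\Sigma'}}\varphi G$. Compute this by \eqref{eq:col}, using isotopies inside $\Na_{\kappa'}$. For each chosen ball $B$, the functor of sections over $B$ commutes with colimits and inverts the continuation maps, by (S3). So $\Psi_pG$ and $\varphi G$ have the same Euler characteristic on $B$. By (S4),
$$\lk(\zeta(\Psi_pG),B)=\lk(\varphi\zeta(G),B)=\lk(\zeta',B).$$
Hence $\zeta(\Psi_pG)$ and $\zeta'$ have the same multiplicities $n_{\sigma,k}$. By proposition \ref{prop:per} they have the same period.
\end{proof}

\section{Derived equivalences vs. analytic continuation}\label{sec:vs}

\begin{theorem}\label{thm:main}
Let $\Sigma,\Sigma'$ be convergent triangulations, and let $p$ be a path in $\Omega$ from a base point of $\Sigma$ to a base point of $\Sigma'$.

i) Up to isomorphism, the equivalence $FM_p:\Db(\PP_{\Sigma'})\to\Db(\PP_\Sigma)$ and its equivariant lift depend only on the homotopy class of $p$. Moreover, $FM_{pp'}\cong FM_p\circ FM_{p'}$.

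ii) For every $\beta\in N_\CC$ and every $Q$, the induced map on equivariant $K$--theory takes $I_{\Sigma'}(\beta)$ onto $I_\Sigma(\beta)$, and \eqref{eq:main} is a commutative diagram of isomorphisms.
\end{theorem}

\begin{proof}
Part $i)$ is proposition \ref{prop:fun}. For $ii)$, let $b\in\Ba$ be generic for both fans. Propositions \ref{prop:per} and \ref{prop:ac}, together with (C3), give
\begin{equation}\label{eq:chi}
\chi_\Sigma(G,AC_p\,\Xi_\Sigma(z,b))=\chi_{\Sigma'}(\Psi_pG,\Xi_{\Sigma'}(z,b))
\end{equation}
for all $G\in\Db_T(\PP_{\bar\Sigma})$.

We claim that $\chi_{\Sigma'}(\Psi_pG,\Psi_pF)=\chi_\Sigma(G,F)$ for $F\in K^T(\PP_\Sigma)$. It suffices to treat sheaves $F$ supported at a fixed point of $\PP_\Sigma$, because their classes span the fiber at $b$. Then $F$ and $\Psi_pF$ have microsupport in $M_\RR\times K$. By (C3), their classes vanish at the fixed points added in the completions. By the localization formula, the two sides of the claim are the values at $e^{2\pi ib}$ of the equivariant Euler pairings on $\PP_{\bar\Sigma'}$ and $\PP_{\bar\Sigma}$. These agree, since $\Psi_p$ is an equivalence commuting with twists by characters.

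The functionals $\chi_\Sigma(G,\cdot)$ separate the functions on $\Bx(\Sigma,b)$. So \eqref{eq:chi} and the claim give
\begin{equation}\label{eq:key}
AC_p\,\Xi_\Sigma(z,b)=FM_p\,\Xi_{\Sigma'}(z,b)
\end{equation}
at the points over generic $b\in\Ba$. On each affine space $\{\lambda:\lambda_j=k_j\text{ for }j\notin\sigma\}$, with $k_j\in\ZZ$ and $\sigma\in\Sigma(d)$, both sides are holomorphic functions of $\lambda$, where $b=A\lambda$ and $r=e^{2\pi i\lambda}$. Hence they agree on all these spaces. The rings $K_r$ are reduced, so \eqref{eq:key} holds as an identity of germs at every $b\in N_\CC$.

By theorem \ref{thm:sol} and Nakayama's lemma, the elements $\Xi_{\Sigma'}(z,\beta-c)$, for $c\in Q$ and $z\in U_{\Sigma'}$, generate $I_{\Sigma'}(\beta)$ over $\Oa_\beta$. Membership in $I_\Sigma(\beta)$ is a vanishing condition on certain tori, so it survives continuation in $z$. By \eqref{eq:key}, $FM_p\,I_{\Sigma'}(\beta)\subset I_\Sigma(\beta)$. The reversed path gives equality.

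Finally, a functional $u\in\Ka_\Sigma(\beta)^\vee$ is a finite combination of Taylor coefficients along the tori $(\CC^*)^\sigma$. It therefore commutes with continuation in $z$. Applying $u$ to \eqref{eq:key} at $b=\beta-c$ gives
$$AC_p\,MS_\Sigma(u)=MS_{\Sigma'}(u\circ FM_p).$$
The horizontal maps of \eqref{eq:main} are isomorphisms by theorem \ref{thm:sol}.
\end{proof}

We now compare with the flop. Assume the Calabi--Yau condition, and let $\Sigma_\pm$ be adjacent. Let $f_\pm:\PP_{\hat\Sigma}\to\PP_{\Sigma_\pm}$ be the weighted blowdowns of \cite[Section 5]{BH}. Let $p$ be the path of \cite[Section 4]{BH}, joined to our base points within the domains of convergence and perturbed into $\Omega$.

\begin{proposition}\label{prop:wall}
On equivariant $K$--theory, $FM_p=(f_+)_*(f_-)^*$. So the pull--push functor computes the Mellin--Barnes continuation of all solutions, for all $\beta$.
\end{proposition}

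\begin{proof}
Let $h\in\LL$ be the primitive relation of the wall, and put $J_\pm=\{j:\pm h_j>0\}$. Let $r$ be a generic point of $(\CC^*)^\sigma$, where $\sigma\in\Sigma_+(d)$. If $\sigma\in\Sigma_-$, then $f_\pm$ are isomorphisms over its chart, and $(f_+)_*(f_-)^*\varphi$ has the value $\varphi(r)$ at $r$. Otherwise $\sigma\supset J_-$, and the value is
\begin{equation}\label{eq:res}
-\sum_{t_0\ne0,1,\infty}{\rm Res}_{t=t_0}\ \varphi(rt^h)\prod_{j\in J_-}\frac{1-r_j^{-1}}{1-r_j^{-1}t^{-h_j}}\ \frac{dt}{t-1}.
\end{equation}
This is the equivariant form of \cite[Proposition 5.2]{BH}. To see it, note that $f_-^*R_j=\hat R^{h_j}f_+^*R_j$, where $\hat R$ is the exceptional line bundle. Over the chart, $f_+$ is the blowup with weights $-h_j$, $j\in J_-$. The residues are the terms of the localization formula for this blowup, with $t$ the value of $\hat R$.

The continuation formula \cite[Theorem 4.10]{BH} is an identity of analytic functions of $r$, valid in particular near $r=1$. On a common cone it leaves the Gamma series unchanged. On the other cones its error term, a multiple of $\prod_{j\in J_+}(1-r_j^{-1})$, vanishes, and its first term cancels the residue at $t=1$. What remains is \eqref{eq:res} with $\varphi=\Xi_{\Sigma_-}$.

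So the pull--push map satisfies \eqref{eq:key} for generic $b$ in an open set. The values of $\Xi_{\Sigma_-}$ span the fibers there, so the two $\CC[T]$-linear maps coincide.
\end{proof}

By remark \ref{rem:bh}, the theorem and this proposition contain \cite[Theorem 5.4]{BH}.

\begin{corollary}\label{cor:sat}
Suppose that $\ZZ(\Aa\cap F)=N\cap\RR F$ for every face $F$ of $K$, and let $\beta\in N$. Let $Z_\Sigma\subset\PP_\Sigma$ be the union of the orbits $O_\tau$ with $\beta\in Q+\ZZ\tau$. Then $\Ka_\Sigma(\beta)$ is the complexified Grothendieck group of the category $\Db_{Z_\Sigma}(\PP_\Sigma)$ of complexes supported on $Z_\Sigma$. Each $FM_p$ restricts to an equivalence between these categories, and it induces the analytic continuation of all solutions along $p$.
\end{corollary}

\begin{proof}
Let $\tau\supset\tau(r)$, and let $F$ be the smallest face containing $\tau$. Then $A\gamma^r\in N\cap\RR F$. By \eqref{eq:face}, $\tau\in\Ua_r$ if and only if $\beta\in Q+\ZZ\tau$. Lemma \ref{lem:k} gives $I_\Sigma(\beta)=K^T(Z_\Sigma)\otimes\Oa_\beta$. Its quotient by $\mathfrak m$ is $K^T(Z_\Sigma\times T)$, by homotopy invariance and localization for $T\subset\CC^d$. This is the nonequivariant Grothendieck group of $Z_\Sigma$.

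By \eqref{eq:face}, the complement of $Z_\Sigma$ is defined by a union of faces of $K$ which does not depend on $\Sigma$. So $FM_p$ preserves these supports, as shown in section \ref{sec:fun}.
\end{proof}

For example, take $\Aa=\{(1,0),(1,1),(1,3),(1,4)\}$, $Q=\NN\Aa$ and $\beta=(1,2)$, the standard rank jump \cite{SST}. For the fan with one maximal cone, $\PP_\Sigma=[\CC^2/\mu_4]$ and $Z_\Sigma$ is the union of the two axes. The untwisted sector has $I_r=(x_1,x_4)$ and contributes $2$. Each of the three twisted sectors contributes $1$. This accounts for all five solutions, while the mirror map of \cite{BH} has rank three.

Without the hypothesis on the faces, no choice of category can work.

\begin{proposition}\label{prop:no}
There are a Calabi--Yau configuration and a parameter $\beta\in N$ for which a monodromy operator of \eqref{eq:gkz} has nonreal trace. In particular, neither this monodromy representation nor its dual is the complexification of an action on an abelian group.
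\end{proposition}

\begin{proof}
In $\ZZ^4$ take $\beta=e_1+e_4$ and
$$(v_1,\dots,v_6)=(e_1,\ e_1+3e_4,\ e_2,\ e_2+e_4,\ e_3,\ e_3+e_4).$$
The weight $(1,1,1,2,1,3)$ gives the maximal cones $\{1,2,3,5\}$, $\{2,3,4,5\}$ and $\{2,4,5,6\}$. There are two twisted sectors. Both have $\tau(r)=\{1,2\}$ and $K_r=\CC\{x_1,x_2,x_3,x_5\}$, and $\mathfrak mK_r$ is the maximal ideal.

For $\gamma^r=(\frac23,\frac13,0,0,0,0)$ we have $\beta-A\gamma^r=0$, so $I_r=K_r$. For $\gamma^r=(\frac13,\frac23,0,0,0,0)$ we have $\beta-A\gamma^r=-e_4$. This vector is not in $\NN\Aa+\ZZ\{1,2\}$, but
$$-e_4=v_1-v_2+2(v_4-v_3)=v_1-v_2+2(v_6-v_5).$$
So $I_r=(x_3,x_5)$. The two sectors thus contribute dimensions $1$ and $2$ to $\Ka_\Sigma(\beta)$.

The loop of $z_1$ around $0$ acts by the transpose of multiplication by $R_1$. By theorem \ref{thm:sol}, its trace is an integer plus $e^{4\pi i/3}+2e^{2\pi i/3}$.
\end{proof}

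\section{Appendices}

\subsection{Smoothing}

\begin{lemma}\label{lem:sm}
There is $C_0$ such that $\epsilon$-smoothings exist for all $\epsilon>0$, and adapted ones exist at the limit points.
\end{lemma}

\begin{proof}
For a small $t>0$ put $a'_j=\max(a_j-t\nu,0)$. Almost everywhere,
$$a_i\,\partial_{v_i}a'_j=B_{ij}+O(t\nu).$$
This is clear where $a_j>t\nu$. Elsewhere the left side vanishes almost everywhere, and $B_{ij}=B_{ji}=a_j\partial_{v_j}a_i=O(t\nu)$ by lemma \ref{lem:br}.

Let $\tilde a(\xi)$ be the average of $a'(\gamma\xi)$ over $\gamma\in GL(N_\RR)$, for a smooth probability density supported within a distance $t'\ll t$ of the identity. Then $\tilde a$ is smooth and homogeneous, and $\tilde a_j$ vanishes near the zero set of $a_j$. This gives (a), for $\bar\Sigma$ at a limit point. The Lipschitz bound gives (b). The left side of (c) differs from the average of $\{f,g\}(m,\gamma\xi)$ by $O((t+t')\nu)$. So (c) follows from lemma \ref{lem:br}.
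\end{proof}

\subsection{Sheaves and isotopies}\label{app:sh}

We write $\Sh$ for the stable $\infty$-category of complexes of sheaves of $\CC$-vector spaces on $\TT$ or on $M_\RR$. Subsets of $T^*\TT$ are conic, and are lifted to $T^*M_\RR$ when needed. Compactness and disjointness refer to their images in the cosphere bundle of $\TT$.

For closed $Z$, the subcategory $\Sh_Z$ of sheaves with microsupport in $Z$ away from the zero section is closed under limits and colimits. Its inclusion has a left adjoint $L_Z$ \cite{Kuo}. Since $\pi^*$ respects microsupports, $L_Z$ commutes with $\pi_!$.

Hamiltonians $H$ are smooth for $\xi\ne0$ and homogeneous of degree one. The flow is $\dot m=\partial_\xi H$, $\dot\xi=-\partial_mH$, and $\{f,H\}$ is the derivative of $f$ along it. An isotopy $\varphi_t$ is \emph{positive along} $S$ if its Hamiltonian is positive on $\varphi_t(S)$. Below, $F$ has microsupport in a compact set $S$.

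\smallskip
(S1) An isotopy acts on $\Sh$ by equivalences, also denoted $\varphi_t$, which move microsupports by $\varphi_t$. They are compatible with composition and with homotopies of isotopies. The family $\varphi_tF$ depends only on the Hamiltonian near the sets $\varphi_t(S)$. This is the theorem of Guillermou, Kashiwara and Schapira \cite[Section 3]{GKS}; see \cite[Section 3]{Kuo} for unbounded complexes. By its uniqueness statement, the equivalences commute with $\pi_!$ and with translations by $M$.

\smallskip
(S2) If $\varphi_t(S)$ misses $Z$ for all $t$, then $L_Z\varphi_tF\cong L_ZF$ naturally in $F$. Indeed, we can cut the Hamiltonian off near $Z$. This does not change $\varphi_tF$, and it makes $\varphi_t$ the identity on $\Sh_Z$.

\smallskip
(S3) If the isotopy is positive along $S$, there are natural continuation maps $\varphi_sF\to\varphi_tF$ for $s\le t$, and $\varphi_tF=\colim_{s<t}\varphi_sF$. If $S$ misses $Z$ between the times $s$ and $t$, then $L_Z$ inverts this map. If it misses the conormals to the boundary of a closed ball $B\subset M_\RR$, then the functor of sections over $B$ inverts it. See \cite[Section 3]{Kuo}; the last statement is noncharacteristic deformation \cite[Section 5.4]{KS}.

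\smallskip
(S4) Let $G$ be constructible with compact support in $M_\RR$, and let $\varphi$ be the end of an isotopy. Suppose that the microsupport of $\varphi G$ misses the conormals to $\partial B$. Then the Euler characteristic of $\varphi G$ on $B$ is the linking number $\lk(\varphi\zeta(G),B)$ of $\varphi\zeta(G)$ with the outward conormal sphere of $B$.

To see this, suppose first that the isotopy is real analytic. The family $\varphi_tG$ is then a constructible sheaf on the product of $M_\RR$ with an interval. Away from the zero section, its characteristic cycle is the cycle swept out by that of $G$. Restriction to a time slice is noncharacteristic, so $\zeta(\varphi G)=\varphi\zeta(G)$ \cite[Section 9.4]{KS}. The formula is now Kashiwara's index theorem \cite[Section 9.5]{KS}. In general, approximate the Hamiltonian by a real analytic one. This changes neither side, by (S1) and noncharacteristic deformation.

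\end{document}
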